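\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\G}{\mathbf G}
\newcommand{\M}{\mathbf M}
\newcommand{\T}{\mathbf T}
\newcommand{\cL}{\mathcal L}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\prf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Closed geodesics and commensurability for locally symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
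\maketitle

\tableofcontents

\newpage

\begin{center}
{\bf Introduction}
\end{center}

A closed geodesic on a locally symmetric space of higher rank has a vector valued length, which lies in a Weyl chamber. Its ordinary length, the quantity that the trace formula ties to the Laplacian, is only the norm of this vector. H. Moscovici and R. Stanton \cite{MS} and, in the Hermitian case, A. Deitmar \cite{D} avoided the difficulty by forming alternating sums of heat traces in which only the Cartan subgroups of splitrank one survive. This leads to zeta functions which compute analytic torsion; see also \cite{Sh,MS2}. Here we keep all Cartan subgroups and show that in the arithmetic case the norms retain enough of the vectors to recover the space, essentially up to commensurability.

Isospectral locally symmetric spaces need not be isometric \cite{Vi}, so commensurability is what one can hope for. For arithmetic hyperbolic manifolds of dimension two and three it was proved by A. Reid \cite{Re}; see also \cite{CHLR}. A. Lubotzky, B. Samuels and U. Vishne \cite{LSV} showed that it can fail for lattices coming from division algebras of degree at least three. The general theory is due to G. Prasad and A. Rapinchuk \cite{PR,PR2}, with contributions by S. Garibaldi \cite{Ga} and S.-K. Yeung \cite{Ye}. For absolutely simple real groups not of type $A_n$ ($n\ge2$), $D_{2n+1}$ or $E_6$ they obtain that isospectral arithmetic quotients are commensurable. In rank at least two, however, this conclusion depends on Schanuel's conjecture. The square of a length is then a sum of squares of logarithms of algebraic numbers, and no known transcendence theorem says when two such sums are equal. C. Bhagwat, S. Pisolkar and C. S. Rajan \cite{BPR} dispensed with the conjecture under the stronger hypothesis that the lattices are representation equivalent.

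We prove the isospectral theorem without any conjecture. Our results are as follows. Let $X$ be an arithmetic locally symmetric manifold of noncompact type, attached to a simply connected semisimple $\Q$-group $\G$. It may be noncompact or reducible, and the metric may be scaled independently on the factors of the universal covering $\tilde X$. Let $\cL(X)$ be the set of lengths of closed geodesics, taken without multiplicities. Two manifolds are {\bf commensurable} if they have isometric finite coverings.

For a prime $p$ the adjoint anisotropic kernel of $\G$ over $\Q_p$ is a product of groups $R_{k/\Q_p}\mathrm{PGL}_1(D)$, where $D$ is a central division algebra over $k$. For almost all $p$ the product is empty. With Euler's function $\varphi$ put
$$
N(\G)=\prod_p\prod_D\varphi(\deg D).
$$
By the tables in \cite{Ti} we have $N(\G)=1$ if $\G$ has no factor of type $A_n$ ($n\geq2$), $D_{2n+1}$ or $E_6$. The same holds for the groups of all quadratic forms and all Hermitian forms over number fields.

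Our main result (Theorem \ref{main}) says that {\it arithmetic manifolds $X_1,X_2$ with $\cL(X_1)=\cL(X_2)$ have isometric universal coverings, that $\G_2$ is an inner twist of $\G_1$ with the same Tits index at every place, and that $X_2$ lies in one of at most $N(\G_1)$ commensurability classes. If $N(\G_1)=1$, then $X_1$ and $X_2$ are commensurable.} It is enough that the two sets agree up to subexponentially many exceptions.

The Laplace spectrum of a compact quotient determines $\cL(X)$. It follows (Theorem \ref{spec}) that {\it two isospectral compact irreducible locally symmetric manifolds of noncompact type, one of which has rank at least two, are locally isometric, and are commensurable unless the type is $A_n$ ($n\geq2$), $D_{2n+1}$ or $E_6$.} By \cite{LSV} some exception is necessary.

We do not decide any single equation between lengths. Instead we count solutions. Pairs of geodesics of equal length give rational points on a set definable with the real exponential function, and there are many of them. The method of J. Pila and A. Wilkie \cite{PW} puts one of these points on an algebraic family of solutions. Along such a family Schanuel's conjecture can be replaced by the theorem of J. Ax \cite{Ax}. This combination is the strategy introduced by Pila and U. Zannier \cite{PZ} for the Manin--Mumford conjecture. Here it yields one pair of sufficiently generic geodesics whose vector valued lengths agree, and one pair turns out to suffice. The passage from a generic element to its torus, and from the torus to the group, follows ideas of \cite{PR0,PR,Ga}. We add a primitivity condition, which recovers the metric and separates the types $B_n$ and $C_n$.

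Prasad and Rapinchuk also treat the weaker hypothesis $\Q\cdot\cL(X_1)=\Q\cdot\cL(X_2)$. It gives no control of heights, and our argument does not remove Schanuel's conjecture from that statement.

\bigskip
\noindent{\bf Notation}

We fix $\Qb\subset\C$ and write $\Q_\infty=\R$. The adjoint group of $\G$ is $\G^\ad$, and $\T^\ad$ is the image in it of a maximal torus $\T$. We call $\T$ {\bf maximally split at $p$} if it contains a maximal $\Q_p$-split torus of $\G$.

The {\bf height} of a rational vector or matrix is the largest absolute value of the numerators and denominators of its entries. A set is {\bf definable} if it is definable, with real parameters, in the real field with the exponential function. This structure is o-minimal \cite{Wi}. For dimension theory and semialgebraic triviality we refer to \cite{vdD}.

\section{Lengths of closed geodesics}

Let $\tilde X$ be a symmetric space of noncompact type. Its irreducible factors belong to noncompact simple real Lie algebras $\fg_v$. On each factor the metric is $a_v$ times the Killing form, for some $a_v>0$. Let $\fa=\bigoplus_v\fa_v$ be a Cartan subspace. It is a Euclidean space, and it has a rational structure for which the restricted roots are rational. The scalar product need not be rational.

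For a real point $g$ of the adjoint group, or of a covering group, let $\lambda(g)$ be the logarithm of the hyperbolic Jordan component, conjugated into the closed positive chamber of $\fa$. Then
\begin{equation}\label{len}
|\lambda(g)|^2=\sum_v a_v\sum_{\mu}(\log|\mu|)^2,
\end{equation}
where $\mu$ runs through the eigenvalues of $\Ad(g)$ on $\fg_v\otimes\C$. For every rational linear form $\chi$ on $\fa$ the function $\exp\chi(\lambda(g))$ is continuous and semialgebraic, being a product of rational powers of spectral radii in algebraic representations.

The element $g$ is {\bf $\R$-regular} if $\lambda(g)$ lies in the open chamber. Such elements are semisimple and form an open set. Each of them commutes with a maximal split torus, and multiplying by elements of this torus we see that $\lambda$ is an open map on that set.

Let $X=\Gamma\backslash\tilde X$ with $\Gamma$ discrete and torsion free. Then $\cL(X)$ is the set of translation lengths $\ell(\gamma)$ of the axial elements $\gamma\in\Gamma$. An element of the adjoint group is axial if and only if it is semisimple with $\lambda(\gamma)\ne0$, and then $\ell(\gamma)=|\lambda(\gamma)|$.

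Let $\G\subset \mathrm{SL}_n$ be a simply connected semisimple $\Q$-group, none of whose $\Q$-simple factors is compact over $\R$. We call $X$ {\bf arithmetic} with group $\G$ if $\tilde X$ is the symmetric space of $\G(\R)$, with any choice of the $a_v$, and $\Gamma$ is a subgroup of $\mathrm{Aut}(\G)(\Q)$ commensurable with the image of $\G(\Z)$. This is the usual notion, since the commensurator of an arithmetic lattice consists of rational automorphisms. By Margulis' theorem \cite{Ma} every irreducible $X$ of finite volume and rank at least two is arithmetic.

In the arithmetic case put $\Gamma^\circ=\Gamma\cap\G^\ad(\Q)$, and let $\tilde\Gamma$ be the preimage of $\Gamma^\circ$ in $\G(\Z)$. These groups are finitely generated and Zariski dense. The cocharacters of a maximal $\R$-split torus of $\G$ form a lattice $\Lambda\subset\fa$.

\begin{lemma}\label{height}
Let $X$ be arithmetic, or compact of rank one and dimension at least three. There are an integer $e\geq1$, a number field $k\subset\R$ with a $\Q$-basis, and a constant $C$ with the following property. For every axial $\delta\in\Gamma$ the power $\delta^e$ lies in the adjoint group, and the characteristic polynomials of $\Ad(\delta^e)$ on the $\fg_v$ have coefficients in $k$. The coordinates of these coefficients form a rational vector $y(\delta)$ of height at most $C\exp(C\ell(\delta))$.
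\end{lemma}

\prf
In the arithmetic case take $e=[\Gamma:\Gamma^\circ]$ and let $k$ be a field of definition of the ideals $\fg_v$. The eigenvalues of $\Ad(\delta^e)$ on the whole Lie algebra of $\G$ form a Galois stable set of algebraic integers. They have absolute value one on the compact ideals and are bounded by means of (\ref{len}) on the others. So the coefficients are integers of $k$ all of whose conjugates are at most $C\exp(C\ell(\delta))$.

In the other case local rigidity allows us to assume that $\Ad(\Gamma)$ has entries in a real number field (\cite{Ra}, Chapters VI and VII). By compactness $\delta$ has a conjugate of word length $O(1+\ell(\delta))$, and heights grow at most exponentially with the word length.
\qed

A real vector $y$ of the same size encodes a list of monic real polynomials, one for each $v$. If their constant terms are nonzero, let $w(y)$ be the list of the numbers $\log|\mu|$ for their roots $\mu$, arranged decreasingly for each $v$. It lies in a coordinate space $\mathcal E$, to which we give the Euclidean norm with weights $a_v$. The exponentials of the coordinates of $w$ are continuous and semialgebraic in $y$. Listing the roots of $\fg_v$, together with zeros, in a suitable order gives a rational isometric embedding $\iota:\fa\to\mathcal E$, depending on $\delta$, with
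\begin{equation}\label{iota}
w(y(\delta))=\iota\,\lambda(\delta^e).
\end{equation}

\section{Rational points and logarithms}

In this section $G=\G(\R)$ is considered as a real algebraic set of matrices. A polynomial is {\bf nontrivial} if it does not vanish identically on $G$. Since $\G$ is irreducible, products of nontrivial polynomials are nontrivial.

\subsection{Semialgebraic sections}

We use the main lemma of \cite{PW}, Proposition 6.2: {\it given a definable family of subsets of $\R^d$ of dimension less than $d$, and $\varepsilon>0$, the rational points of height at most $H$ on any member lie on $O(H^\varepsilon)$ algebraic hypersurfaces of bounded degree.} Both bounds depend only on the family and on $\varepsilon$. It is stated there for subsets of the unit cube, to which one reduces by the maps $x_i\mapsto\pm x_i^{\pm1}$.

Let $Z\subset G\times\R^b$. We say that $(g,y)\in Z$ {\bf lies on a section} if there is a continuous semialgebraic map $s$ from a neighbourhood of $g$ in $G$ to $\R^b$ with $s(g)=y$ whose graph is contained in $Z$. The next lemma is a variant of the counting theorem of \cite{PW} and is proved by the same induction.

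\begin{lemma}\label{count}
Let a definable family of sets $Z\subset G\times\R^b$ and $\varepsilon>0$ be given. There is a constant $c$ such that for each member $Z$ and each $H\geq1$ there is a nontrivial polynomial $f$ of degree at most $cH^\varepsilon$ with this property: every rational point $(g,y)\in Z$ of height at most $H$ with $f(g)\ne0$ lies on a section.
\end{lemma}

\prf
We prove the assertion for the points of $A\cap Z$, uniformly as $A$ runs through a semialgebraic family of subsets of $G\times\R^b$ of dimension at most $d$. The case $A=G\times\R^b$ is the lemma. We use induction on $d$.

First consider the interior of $A\cap Z$ relative to $A$. By semialgebraic triviality, the product of the parameter space of the sets $A$ with $G$ has a finite semialgebraic partition over whose pieces the family is trivial. Fix the parameter of $A$. Let $f_0$ be the product of those polynomials in a description of the pieces which are nontrivial at this parameter. Its degree is bounded. If $f_0(g)\neq0$, a neighbourhood of $g$ lies in a single piece. So every $(g,y)\in A$ is on the graph of a continuous semialgebraic local section of $A$. If $(g,y)$ is an interior point of $A\cap Z$, this graph lies in $Z$ after shrinking the neighbourhood.

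The remaining points of $A\cap Z$ form a definable set $Z'$ in the frontier of $A\setminus Z$. Hence $\dim Z'<d$, and $Z'$ is empty if $d=0$. Apply the quoted lemma to the images of $Z'$ under all coordinate projections $\pi$ to $\R^d$. The rational points of $Z'$ of height at most $H$ then lie in $O(H^{\varepsilon/2})$ sets
$$
A\cap\bigcap_\pi\pi^{-1}(Y_\pi),
$$
with hypersurfaces $Y_\pi$ of bounded degree. These sets have dimension less than $d$ and belong to one semialgebraic family. By induction each is dealt with by a polynomial of degree $O(H^{\varepsilon/2})$. The product of these polynomials and $f_0$ is the required $f$.
\qed

\subsection{Quadratic relations between logarithms}

\begin{lemma}\label{logs}
Let $V_1,V_2$ be Euclidean spaces with rational structures, let $U\subset G$ be open and semialgebraic, and let $\Psi=(\Psi_1,\Psi_2):U\to V_1\oplus V_2$. Assume that $\exp(\chi\circ\Psi)$ is continuous and semialgebraic for every rational linear form $\chi$, that $\Psi_1$ is an open map, and that $|\Psi_1|=|\Psi_2|$ on $U$. Then for every $g\in U$ there is a rational linear isometric embedding $\sigma:V_1\to V_2$ with $\Psi_2(g)=\sigma\Psi_1(g)$.
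\end{lemma}

\prf
The map $\Psi$ is analytic on a dense open semialgebraic subset of $U$. This subset has finitely many components, so $g$ is in the closure of one of them, say $\Omega$. Fix $z\in\Psi(\Omega)$ and let $V$ be the smallest rational subspace with $\Psi(\Omega)\subset z+V$.

Choose rational linear forms $\chi_1,\dots,\chi_d$ which are coordinates on $V$, and put $u_j=\chi_j\circ\Psi$. By minimality of $V$ the $u_j$ are linearly independent over $\Q$ modulo constants. Let $\rho$ be the generic rank of their Jacobian matrix. Ax's theorem (\cite{Ax}, Theorem 3) states that then
$$
\mathrm{trdeg}_\R\,\R(u_1,\dots,u_d,\exp u_1,\dots,\exp u_d)\geq d+\rho .
$$
The $\exp u_j$ are algebraic functions on $G$, so they generate a field of transcendence degree $\rho$. Hence the $u_j$ are algebraically independent, which means that $\Psi(\Omega)$ is Zariski dense in $z+V$.

The quadratic form $|x_1|^2-|x_2|^2$ therefore vanishes on $z+V$, and so on the vector space $V'=V+\R z$. It follows that the projection $V'\to V_1$ is injective. The projection $V\to V_1$ is surjective, because $\Psi_1(\Omega)$ is open. Thus $V'=V$, and $V$ is the graph of a rational isometric embedding. By continuity $\Psi(g)\in V$.
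\qed

\section{Generic geodesics}

Let $X$ be arithmetic with group $\G$. Fix a finite Galois extension $L/\Q$ over which $\G$ splits, a finite set $S$ of places containing $\infty$, and an integer $m\geq1$.

\subsection{Congruence conditions}

The centralizer of a regular semisimple $\gamma\in\tilde\Gamma$ is a maximal $\Q$-torus $\T$. Let $P$ be its character group, $W$ its Weyl group, and $F$ its splitting field over $L$. The group $\Gal(F/L)$ acts on $P$ as a subgroup of $W$. We call $\gamma$ {\bf generic} if
\begin{itemize}
\item[(a)] $\Gal(F/L)=W$,
\item[(b)] $\gamma$ is $\R$-regular and $\T$ is maximally split at every $p\in S$,
\item[(c)] for every prime $r\mid m$ and every $\chi\in P\setminus rP$, the number $\chi(\gamma)$ is not the product of a root of unity in $F$ and an $r$-th power in $F$.
\end{itemize}
Elements with (a) and (b) were constructed in \cite{PR0,PR}, by the method used in the next proof.

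\begin{lemma}\label{coset}
There are a normal subgroup $\Delta\subset\tilde\Gamma$ of finite index and $\gamma_0\in\tilde\Gamma$ such that all $\R$-regular elements of $\gamma_0\Delta$ are generic.
\end{lemma}

\prf
By strong approximation the closure of $\tilde\Gamma$ in $\prod_p\G(\Z_p)$ contains an open subgroup $\prod_pU_p$, with $U_p=\G(\Z_p)$ for almost all $p$. It suffices to impose nonempty open conditions in $U_p$ at finitely many distinct primes. We use two facts. Every maximal torus over $\Q_p$ has regular elements in $U_p$. If $t$ is such an element, every element close to $t$ is conjugate under $\G(\Q_p)$ to an element of the same torus close to $t$.

At a finite $p\in S$ we ask that $\gamma$ be close to a regular element of a maximally split torus. At infinity (b) follows from $\R$-regularity.

For every conjugacy class of $W$ choose a new prime $p$ which splits completely in $L$. The split group $\G$ over $\Q_p$ has an unramified maximal torus on which Frobenius acts through this class. We ask that $\gamma$ be close to a regular element of it. Then $\Gal(F/L)$ meets every conjugacy class of $W$, which gives (a).

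For (c), let $\nu$ be a common multiple of the orders of all roots of unity in extensions of $L$ of degree at most $|W|$. Let $\T_0$ be a split maximal torus over $L$. Conjugation identifies $P$ with its character group $P_0$, up to $W$. For each $r\mid m$ and each nonzero class $\chi\in P_0/rP_0$ choose a new large prime $p\equiv1\bmod r\nu$ which splits completely in $L$, and embed $L$ in $\Q_p$. Some cocharacter of $\T_0$ pairs with $\chi$ to a number prime to $r$. Hence there is a regular $t\in\T_0(\Q_p)\cap U_p$ for which $\chi(t)$ is not an $r$-th power. If $\gamma$ is close to $t$, then $F$ embeds in $\Q_p$, and some $W$-translate of $\chi$ has a value at $\gamma$ which is not an $r$-th power in $\Q_p$. All roots of unity of $F$ are $r$-th powers in $\Q_p$. So (c) holds for this translate, and by (a) for the whole $W$-orbit.
\qed

\begin{lemma}\label{irr}
Let $\gamma$ be generic. Every $\Gal(\Qb/\Q)$-submodule of $P\otimes\Q$ is a sum of summands belonging to $\Q$-simple factors of $\G$. The Galois equivariant map
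$$
P\otimes\Q\longrightarrow\Qb^\times\otimes\Q,\qquad\chi\mapsto\chi(\gamma),
$$
is injective, and $\lambda(\gamma)$ lies in no proper rational subspace of $\fa$.
\end{lemma}

\prf
The components of the root system span pairwise nonisomorphic irreducible $W$-modules. The Galois group permutes the components of each $\Q$-simple factor transitively. With (a) this gives the first claim. Each $\Q$-simple factor is noncompact and $\gamma$ is $\R$-regular, so the kernel of the map contains none of the summands and is zero. Finally, a rational linear form on $\fa$ has a multiple which comes from a character $\chi\in P$ defined over $\R$. If it vanishes at $\lambda(\gamma)$, then $\chi(\gamma)=\pm1$, whence $\chi=0$.
\qed

\subsection{Escape from hypersurfaces}

\begin{lemma}\label{dense}
There is $\eta>0$ such that for all large $H$ no nontrivial polynomial of degree at most $H^\eta$ vanishes at all generic elements of height at most $H$.
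\end{lemma}

\prf
Let $f$ be a nontrivial polynomial vanishing at these elements. They impose rational linear conditions, so we may assume that $f$ has rational coefficients. Take $\gamma_0\Delta$ from Lemma \ref{coset}. Since $\Delta$ is Zariski dense, the theorem of Abels, Margulis and Soifer \cite{AMS} provides a finite set $B\subset\Delta$ such that for every $g\in\G(\R)$ one of the elements $\beta g$, $\beta\in B$, is $\R$-regular. The nontrivial polynomial
$$
f_1(g)=\prod_{\beta\in B}f(\beta\gamma_0g)
$$
therefore vanishes at all elements of $\Delta$ of height at most $c_1H$, with a constant $c_1>0$.

For large primes $p$ the group $\Delta$ maps onto $\G(\F_p)$. The Cayley graphs of these quotients with respect to a fixed finite generating set of $\Delta$ are expanders (\cite{SV}, Theorem 1), so their diameters are $O(\log p)$. Hence every element of $\G(\F_p)$ has a lift to $\Delta$ of height at most $p^{C}$. Choose a prime $p$ between $\frac12(c_1H)^{1/C}$ and $(c_1H)^{1/C}$.

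Fix a monomial order refining the degree. The standard monomials form a basis of the coordinate ring of $\G$, and also of its reduction modulo every large prime. Write $f_1$ in this basis, which does not raise the degree, and scale it to have coprime integer coefficients. Its reduction is then a nonzero function on the geometrically integral variety $\G_{\F_p}$ which vanishes on $\G(\F_p)$. By B\'ezout's theorem such a function has $O(\deg(f_1)\,p^{\dim\G-1})$ rational zeros, while $|\G(\F_p)|\geq\frac12p^{\dim\G}$. So $\deg f\geq c_2p$, and any $\eta<1/C$ will do.
\qed

\subsection{A pair of geodesics with the same vector valued length}

From now on an index $i=1,2$ marks the objects belonging to a manifold $X_i$. We call a set of positive numbers {\bf sparse} if the number $n(R)$ of its elements up to $R$ satisfies
$$
\liminf_{R\to\infty}\frac{\log(1+n(R))}{R}=0 .
$$

\begin{proposition}\label{pair}
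Let $X_1$ be arithmetic, let $X_2$ and $e$ be as in Lemma \ref{height}, and assume that $\cL(X_1)\setminus\cL(X_2)$ is sparse. For any choice of $L,S,m$ there are a generic $\gamma\in\tilde\Gamma_1$, an axial $\delta\in\Gamma_2$ and a rational isometric embedding $\sigma:\fa_1\to\fa_2$ such that
$$
\lambda(\delta^e)=e\,\sigma\lambda(\gamma).
$$
In particular the rank of $X_1$ is at most the rank of $X_2$.
\end{proposition}

\prf
Let $w$ be the function attached to $X_2$ in section 1. Consider the definable sets
$$
Z=\{(g,y):|w(y)|=e|\lambda(g)|\},\qquad Z_t=\{g:|\lambda(g)|=t\},
$$
where $g\in\G_1(\R)$. A generic $\gamma$ of height at most $H$ has length at most $R=C_1\log H$. If $\delta\in\Gamma_2$ has the same length, then by Lemma \ref{height} the pair $(\gamma,y(\delta))$ is a rational point of $Z$ of height at most $H^{C_2}$.

Let $\eta$ be as in Lemma \ref{dense}. There are arbitrarily large $H$ for which $\cL(X_1)\setminus\cL(X_2)$ has at most $H^{\eta/4}$ elements $t\leq R$. Apply Lemma \ref{count} to $Z$ with height $H^{C_2}$, and, with $b=0$, to $Z_t$ for each of these $t$. We can arrange that every polynomial obtained has degree $O(H^{\eta/4})$. For large $H$ their product $f$ has degree at most $H^\eta$. So there is a generic $\gamma$ of height at most $H$ with $f(\gamma)\ne0$.

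If $\gamma$ were in one of the sets $Z_t$, then $|\lambda|$ would be constant near $\gamma$. This is impossible, since $\lambda$ is open there. Thus $\ell(\gamma)=\ell(\delta)$ for some axial $\delta\in\Gamma_2$, and $(\gamma,y(\delta))$ lies on a section $s$ of $Z$. We may assume that the domain of $s$ consists of $\R$-regular elements. Lemma \ref{logs}, applied to $\Psi=(\lambda,e^{-1}w\circ s)$, gives a rational isometric embedding $\sigma':\fa_1\to\mathcal E$ with
$$
e\,\sigma'\lambda(\gamma)=w(y(\delta))=\iota\,\lambda(\delta^e),
$$
where $\iota$ is as in (\ref{iota}). The preimage of $\iota(\fa_2)$ under $\sigma'$ is a rational subspace containing $\lambda(\gamma)$. By Lemma \ref{irr} it is all of $\fa_1$, and we put $\sigma=\iota^{-1}\sigma'$.
\qed

\section{Comparison of the tori}

In this section $X_1$ and $X_2$ are both arithmetic, and the symmetric difference of $\cL(X_1)$ and $\cL(X_2)$ is sparse. Proposition \ref{pair} then applies in both directions. So an inequality between invariants of $X_1$ and $X_2$ which follows from it is in fact an equality. We refer to this as {\bf symmetry}.

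Let $S$ consist of $\infty$ and the primes at which $\G_1$ or $\G_2$ is not quasi-split. Choose $L$ so large that both groups split over $L$ and that $\Gamma_i^\circ$ lies in the image of $\G_i(L)$ for $i=1,2$. This is possible because $\Gamma_i^\circ$ is finitely generated. For the moment $m$ is arbitrary.

Take $\gamma,\delta,\sigma$ from Proposition \ref{pair}. Let $\T_1$ be the centralizer of $\gamma$, and let $\T_2$ be a maximal $\Q$-torus of $\G_2$ with $\delta^e\in\T_2^\ad(\Q)$. Write $P_i,\Phi_i,W_i$ for the character groups, root systems and Weyl groups.

\begin{lemma}\label{isog}
The element $\delta$ lies in $\T_2^\ad(\Q)$. Evaluation at $\gamma$ and at $\delta$ identifies $P_1\otimes\Q$ and $P_2\otimes\Q$ with one and the same Galois submodule $E$ of $\Qb^\times\otimes\Q$. In $\mathrm{GL}(E)$ we have $W_1=W_2$. The torus $\T_2$ is maximally split at every $p\in S$, and the induced identification $\fa_1=\fa_2$ is the isometry $\sigma$.
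\end{lemma}

\prf
Let $E_1$ be the image of $P_1\otimes\Q$ under evaluation at $\gamma$. Let $E_2$ be the image of $P_2\otimes\Q$ under the linear map which sends a root $\alpha$ to $\alpha(\delta^e)^{1/e}$. Since $E_2$ is Galois stable, it contains the absolute values of the eigenvalues of $\Ad(\delta^e)$. Hence it contains $\exp\chi(\lambda(\delta^e))$ for every rational linear form $\chi$ on $\fa_2$. As $\sigma$ is rational and injective, $E_2$ also contains $\exp\chi(\lambda(\gamma))$ for every rational linear form $\chi$ on $\fa_1$. So $E_2$ has nonzero intersection with the summand of $E_1$ belonging to any $\Q$-simple factor. Lemma \ref{irr} gives $E_1\subset E_2$, and therefore
$$
\dim\T_1=\dim E_1\leq\dim E_2\leq\dim\T_2 .
$$
By symmetry we have equality throughout. Thus $E_1=E_2=E$, and both evaluation maps are injective.

In particular $\delta^e$ generates a Zariski dense subgroup of $\T_2^\ad$. The automorphism $\delta$ commutes with $\delta^e$, so it fixes $\T_2$ pointwise and belongs to $\T_2^\ad(\Q)$.

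The image of $\Gal(\Qb/L)$ in $\mathrm{GL}(E)$ equals $W_1$ and is contained in $W_2$. By symmetry the two groups have the same order. For $p\in S$ the $\Q_p$-rank of either torus is the dimension of the invariants of a decomposition group in $E$. So the $\Q_p$-rank of $\G_1$ equals that of $\T_2$, which is at most that of $\G_2$. By symmetry $\T_2$ is maximally split at $p$.

We can now identify $\fa_i$ with the Lie algebra of the $\R$-split part of $\T_i$, in such a way that $\lambda(\gamma)$ and $\lambda(\delta)$ are the logarithms of the hyperbolic components. Both spaces become the part of $\mathrm{Hom}(E,\R)$ fixed by complex conjugation, and both vectors become $x\mapsto\log|x|$. The resulting rational map $\fa_1\to\fa_2$ agrees with $\sigma$ at $\lambda(\gamma)$, hence everywhere by Lemma \ref{irr}.
\qed

\begin{proposition}\label{roots}
If $m$ is sufficiently divisible, then $\Phi_1=\Phi_2$ and $P_1=P_2$ in $E$. Corresponding noncompact simple real ideals carry the same constant $a_v$.
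\end{proposition}

\prf
The two root systems have the same reflections. So their components span the same subspaces of $E$, and the $\Q$-simple factors, the simple real ideals and the noncompact simple real ideals of the two groups correspond. Each root of $\Phi_2$ is a positive rational multiple of a root of $\Phi_1$. The multiplier is constant on orbits of the Weyl group and of the Galois group. By integrality of the Cartan numbers we have on each $\Q$-simple factor
$$
\Phi_2=q\,\Phi_1\qquad\mbox{or}\qquad\Phi_2=q\,\Phi_1^\dagger
$$
with a positive rational number $q$. The second case can only occur if there are two root lengths. Here $\Phi^\dagger$ is the dual system, obtained by multiplying the short roots by $2$, or by $3$ in type $G_2$.

Choose a noncompact ideal $\fg_v$ in this factor. Since $\sigma$ is an isometry,
\begin{equation}\label{scale}
a_{1,v}\sum_{\alpha\in\Phi_1}\alpha(x)^2=a_{2,v}\sum_{\alpha\in\Phi_2}\alpha(x)^2,\qquad x\in\fa_v .
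\end{equation}
The quotient of the two sums is $q^2$ times a number which depends only on the type and on the case. There are finitely many ways of matching the ideals, so $q$ lies in a finite set determined by $X_1$ and $X_2$. Hence $m_0P_2\subset P_1$ for an integer $m_0\geq 1$ which does not depend on $m$, $\gamma$ or $\delta$. We take $m$ divisible by $m_0$.

We claim that $P_2\subset P_1$. Otherwise there are a prime $r\mid m$ and $\chi_2\in P_2$ such that $\chi_1=r\chi_2$ lies in $P_1\setminus rP_1$. Lift $\delta$ to $\tilde\delta\in\T_2(L)$. The splitting field $F$ of $\T_1$ over $L$ also splits $\T_2$, so $\chi_2(\tilde\delta)\in F$. The numbers $\chi_1(\gamma)$ and $\chi_2(\tilde\delta)^r$ agree in $\Qb^\times\otimes\Q$, so they differ by a root of unity. This contradicts (c).

Passing to cocharacters fixed by complex conjugation we get $\sigma\Lambda_1\subset\Lambda_2$. So the covolume of $\Lambda_2$ is at most that of $\Lambda_1$. By symmetry they are equal, and $\sigma\Lambda_1=\Lambda_2$. Both lattices are direct sums of lattices $\Lambda_{i,v}\subset\fa_v$. If $\Phi_2=q\Phi_1$ on the factor containing $\fg_v$, then $\Lambda_{2,v}=q^{-1}\Lambda_{1,v}$, so $q=1$.

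It remains to exclude $\Phi_2=q\Phi_1^\dagger$. If $\fg_v$ is split or complex, then $\Lambda_{i,v}$ is the coroot lattice of a component of $\Phi_i$. Its shortest nonzero vectors are the coroots of the long roots. They lie on different lines for $i=1$ and $i=2$, a contradiction.

If $\fg_v$ is neither split nor complex, we use that both tori are maximally split at infinity. We obtain two Satake diagrams with the same black and white vertices and opposite arrows, and both colours occur. By the tables in \cite{Ti} there is no such pair. Indeed, the first vertex of a diagram with both colours is white in type $B_n$ and black in type $C_n$; this includes $n=2$. In type $F_4$ the only white vertex is the short end, and in type $G_2$ there is no such diagram.

So $\Phi_1=\Phi_2$. The weight lattices then agree as well, and (\ref{scale}) gives $a_{1,v}=a_{2,v}$.
\qed

\section{The commensurability theorem}

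Let $p$ be a place of $\Q$ and let $\M$ be the centralizer of a maximal $\Q_p$-split torus in $\G^\ad$. Then $\M^\ad$ is anisotropic. Let $Y_p\subset H^1(\Q_p,\G^\ad)$ consist of the classes of those cocycles with values in $\M$ for which the twist of $\M^\ad$ is again anisotropic. This set contains the trivial class and does not depend on the choice of $\M$.

\begin{lemma}\label{local}
The set $Y_\infty$ has one element, and $\prod_p|Y_p|\leq N(\G)$. If $\G$ and an inner twist of it are both quasi-split over $\Q_p$, then the class of the twist is trivial.
\end{lemma}

\prf
The centre of $\M$ is a torus. Its character group has as a basis the simple roots outside $\M$, which are permuted by the Galois group. So its first cohomology vanishes by Hilbert's Theorem 90, and
$$
H^1(\Q_p,\M)\longrightarrow H^1(\Q_p,\M^\ad)
$$
is injective. It is thus enough to count the classes on the right with anisotropic twist.

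For $p=\infty$ the classes on the right are the conjugacy classes of elements of order at most two in the compact group $\M^\ad(\R)$. Only the identity gives a compact twist. For finite $p$ the group $\M^\ad$ is a product of groups $R_{k/\Q_p}\mathrm{PGL}_1(D)$ (\cite{PlR}, Theorem 6.5). The classes for one factor correspond to the central simple $k$-algebras of the same degree as $D$, and $\varphi(\deg D)$ of these are division algebras.

In the quasi-split case we can change the cocycle so that it preserves a Borel subgroup and a maximal torus of it, both defined over $\Q_p$. It then has values in a group $\M$ which is a torus, and the first paragraph shows that it is trivial.
\qed

\begin{theorem}\label{main}
Let $X_1,X_2$ be arithmetic locally symmetric manifolds with groups $\G_1,\G_2$. Assume that $\cL(X_1)=\cL(X_2)$, or only that the symmetric difference of these sets is sparse. Then:
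\begin{itemize}
\item[(i)] The universal coverings of $X_1$ and $X_2$ are isometric.
\item[(ii)] The group $\G_2$ is an inner twist of $\G_1$ with the same Tits index at every place.
\item[(iii)] For given $X_1$, the manifolds $X_2$ which satisfy the hypothesis fall into at most $N(\G_1)$ commensurability classes. In particular $X_1$ and $X_2$ are commensurable if $N(\G_1)=1$.
\end{itemize}
\end{theorem}

\prf
Proposition \ref{roots} gives a $\Q$-isomorphism $\T_1\to\T_2$ which respects the roots. It extends to an isomorphism $\psi:\G_1\to\G_2$ over $\Qb$. For $\tau\in\Gal(\Qb/\Q)$ the automorphism $z_\tau=\psi^{-1}\circ\tau(\psi)$ fixes $\T_1$ pointwise. So $z$ is a cocycle with values in $\T_1^\ad$, and $\G_2$ is the inner twist of $\G_1$ by $z$. At $p\in S$ both tori are maximally split, and at the other places both groups are quasi-split. This proves (ii).

For $p\in S$ let $\M$ be the centralizer of the $\Q_p$-split part of $\T_1^\ad$. The cocycle $z$ has values in $\M$, and the twist of $\M^\ad$ is anisotropic since $\T_2$ is maximally split. Together with the last part of Lemma \ref{local} this shows that the class of $z$ lies in $Y_p$ for every $p$.

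In particular $z$ is trivial at infinity. So $\psi$ becomes an $\R$-isomorphism after composition with an inner automorphism. This composition does not change the correspondence of the simple ideals. An isomorphism preserves Killing forms, and corresponding constants $a_v$ agree by Proposition \ref{roots}. This proves (i).

The Hasse principle for adjoint groups (\cite{PlR}, Theorem 6.22) says that
$$
H^1(\Q,\G_1^\ad)\longrightarrow\prod_pH^1(\Q_p,\G_1^\ad)
$$
is injective. By Lemma \ref{local} the class of $z$ therefore belongs to a set of at most $N(\G_1)$ elements which depends on $\G_1$ only. Suppose that $X_2$ and $X_2'$ lead to the same class, with isomorphisms $\psi$ and $\psi'$. Then $\psi'\circ\mathrm{Int}(g)\circ\psi^{-1}$ is defined over $\Q$ for a suitable $g$. As before it induces an isometry $\tilde X_2\to\tilde X_2'$. It carries $\Gamma_2$ to an arithmetic subgroup of $\mathrm{Aut}(\G_2')(\Q)$, which is commensurable with $\Gamma_2'$. This proves (iii).
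\qed

For example, if $N(\G_1)=1$ and $X_2$ is not commensurable with $X_1$, then there is $c>0$ such that for all large $R$ at least $\exp(cR)$ numbers up to $R$ are lengths on exactly one of the two manifolds.

\begin{theorem}\label{spec}
Let $X_1,X_2$ be compact locally symmetric manifolds of noncompact type whose Laplacians on functions have the same spectrum, with multiplicities. Assume either that both are arithmetic, or that both are irreducible and $X_1$ has rank at least two. Then both are arithmetic and the conclusions of Theorem \ref{main} hold. In particular they are locally isometric, and they are commensurable if $\G_1$ has no factor of type $A_n$ ($n\geq2$), $D_{2n+1}$ or $E_6$.
\end{theorem}

\prf
Isospectral compact locally symmetric spaces of nonpositive curvature have the same set of lengths of closed geodesics. This is Theorem 10.1 of \cite{PR}, which rests on \cite{DG,DKV} and does not involve Schanuel's conjecture. In the first case we can apply Theorem \ref{main} at once.

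In the second case $X_1$ is arithmetic by Margulis' theorem, and $\dim X_2=\dim X_1\geq4$ by Weyl's law. If $X_2$ had rank one, Proposition \ref{pair} would apply and give a contradiction. So $X_2$ has rank at least two and is arithmetic as well.
\qed

We finally specialize to the Hermitian spaces considered in \cite{D}. The groups in the next statement have types $C_n$, $B_n$, $D_{2n}$ and $E_7$.

\begin{corollary}
Let $\tilde X$ be a Hermitian symmetric space of rank at least two whose irreducible factors belong to groups $\mathrm{Sp}(2n,\R)$ with $n\geq1$, $\mathrm{SO}(2,n)$ with $4\nmid n$, $\mathrm{SO}^*(4n)$ or $E_{7(-25)}$. Let $X$ be a compact irreducible manifold covered by $\tilde X$. Then every compact irreducible locally symmetric manifold of noncompact type which is isospectral to $X$ has a finite Riemannian covering in common with $X$. \qed
\end{corollary}

\begin{thebibliography}{99}
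\small

\bibitem{AMS} {\bf Abels, H.; Margulis, G.; Soifer, G.:} {\it Semigroups containing proximal linear maps.} Israel J. Math. 91, 1--30 (1995).

\bibitem{Ax} {\bf Ax, J.:} {\it On Schanuel's conjectures.} Ann. Math. 93, 252--268 (1971).

\bibitem{BPR} {\bf Bhagwat, C.; Pisolkar, S.; Rajan, C.S.:} {\it Commensurability and representation equivalent arithmetic lattices.} Int. Math. Res. Not. (2014).

\bibitem{CHLR} {\bf Chinburg, T.; Hamilton, E.; Long, D.; Reid, A.:} {\it Geodesics and commensurability classes of arithmetic hyperbolic 3-manifolds.} Duke Math. J. 145, 25--44 (2008).

\bibitem{D} {\bf Deitmar, A.:} {\it Holomorphic torsion for Hermitian locally symmetric spaces.} arXiv:dg-ga/9603001 (1996).

\bibitem{vdD} {\bf van den Dries, L.:} {\it Tame Topology and O-minimal Structures.} Cambridge University Press 1998.

\bibitem{DG} {\bf Duistermaat, J.J.; Guillemin, V.:} {\it The spectrum of positive elliptic operators and periodic bicharacteristics.} Invent. Math. 29, 39--79 (1975).

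\bibitem{DKV} {\bf Duistermaat, J.J.; Kolk, J.A.C.; Varadarajan, V.S.:} {\it Spectra of compact locally symmetric manifolds of negative curvature.} Invent. Math. 52, 27--93 (1979).

\bibitem{Ga} {\bf Garibaldi, S.:} {\it Outer automorphisms of algebraic groups and determining groups by their maximal tori.} Michigan Math. J. 61, 227--237 (2012).

\bibitem{LSV} {\bf Lubotzky, A.; Samuels, B.; Vishne, U.:} {\it Division algebras and noncommensurable isospectral manifolds.} Duke Math. J. 135, 361--379 (2006).

\bibitem{Ma} {\bf Margulis, G.:} {\it Discrete Subgroups of Semisimple Lie Groups.} Springer 1991.

\bibitem{MS} {\bf Moscovici, H.; Stanton, R.:} {\it R-torsion and zeta functions for locally symmetric manifolds.} Invent. Math. 105, 185--216 (1991).

\bibitem{MS2} {\bf Moscovici, H.; Stanton, R.; Frahm, J.:} {\it Holomorphic torsion and geometric zeta functions for certain Hermitian locally symmetric manifolds.} arXiv:1802.08886 (2018).

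\bibitem{PW} {\bf Pila, J.; Wilkie, A.:} {\it The rational points of a definable set.} Duke Math. J. 133, 591--616 (2006).

\bibitem{PZ} {\bf Pila, J.; Zannier, U.:} {\it Rational points in periodic analytic sets and the Manin--Mumford conjecture.} Rend. Lincei Mat. Appl. 19, 149--162 (2008).

\bibitem{PlR} {\bf Platonov, V.; Rapinchuk, A.:} {\it Algebraic Groups and Number Theory.} Academic Press 1994.

\bibitem{PR0} {\bf Prasad, G.; Rapinchuk, A.:} {\it Existence of irreducible $\R$-regular elements in Zariski-dense subgroups.} Math. Res. Lett. 10, 21--32 (2003).

\bibitem{PR} {\bf Prasad, G.; Rapinchuk, A.:} {\it Weakly commensurable arithmetic groups and isospectral locally symmetric spaces.} Publ. Math. IH\'ES 109, 113--184 (2009).

\bibitem{PR2} {\bf Prasad, G.; Rapinchuk, A.:} {\it Local-global principles for embedding of fields with involution into simple algebras with involution.} Comment. Math. Helv. 85, 583--645 (2010).

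\bibitem{Ra} {\bf Raghunathan, M.S.:} {\it Discrete Subgroups of Lie Groups.} Springer 1972.

\bibitem{Re} {\bf Reid, A.:} {\it Isospectrality and commensurability of arithmetic hyperbolic 2- and 3-manifolds.} Duke Math. J. 65, 215--228 (1992).

\bibitem{SV} {\bf Salehi Golsefidy, A.; Varj\'u, P.:} {\it Expansion in perfect groups.} GAFA 22, 1832--1891 (2012).

\bibitem{Sh} {\bf Shen, S.:} {\it Analytic torsion, dynamical zeta functions, and the Fried conjecture.} Anal. PDE 11, 1--74 (2018).

\bibitem{Ti} {\bf Tits, J.:} {\it Classification of algebraic semisimple groups.} Proc. Sympos. Pure Math. 9, 33--62 (1966).

\bibitem{Vi} {\bf Vign\'eras, M.-F.:} {\it Vari\'et\'es riemanniennes isospectrales et non isom\'etriques.} Ann. Math. 112, 21--32 (1980).

\bibitem{Wi} {\bf Wilkie, A.:} {\it Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function.} J. Amer. Math. Soc. 9, 1051--1094 (1996).

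\bibitem{Ye} {\bf Yeung, S.-K.:} {\it Isospectral problem of locally symmetric spaces.} Int. Math. Res. Not. (2011).

\end{thebibliography}
\end{document}
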